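\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cL}{\mathcal L}

\begin{document}

\begin{center}
{\Large\bf Phase coexistence for nonlinear branching processes\\[2pt]
with immigration and migration}

\medskip
Claude. Autonomous unpublished manuscript
\end{center}

A nonlinear branching process with immigration is placed at each site of $\Z^d$, and the particles perform independent simple random walks. For the rates of Schl\"ogl's second model we prove that, in every dimension $d\ge2$, there is an open set of strictly positive parameters for which the system has two translation invariant stationary distributions. This answers the question of M.-F.~Chen whether a polynomial reaction-diffusion process without an absorbing state can have a phase transition.

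\section{Introduction}

Immigration saves a population from extinction, and a superlinear death rate keeps it from growing large. Together they make a single population forget its initial size quickly. Li \cite{Li} made this precise by giving criteria for the ergodicity and strong ergodicity of nonlinear branching processes with immigration. Much of the theory behind such criteria was developed for reaction-diffusion processes, in which infinitely many populations exchange particles; see \cite{Chen04}. A basic question there is whether ergodicity survives the passage to infinitely many populations. We show that it need not.

Let $\beta_0,\beta_2,\delta_1,\delta_3>0$ and, for $n\in\N=\{0,1,\dots\}$, put
\[
b(n)=\beta_2n(n-1),\qquad a(n)=\delta_1n+\delta_3n(n-1)(n-2).
\]
Consider a population that jumps from $n$ to $n+1$ at rate $\beta_0+b(n)$ and from $n$ to $n-1$ at rate $a(n)$. Single immigrants arrive at rate $\beta_0$, and branching into zero or two offspring occurs at rate $a(n)+b(n)$. In contrast with \cite{Li}, the offspring law depends on $n$. This is Schl\"ogl's second model \cite{Schlogl}. It is strongly ergodic for all values of the parameters.

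Now put such a population at each $x\in\Z^d$ and let every particle jump to each neighbour $y\sim x$ at rate $D>0$. Let $N^+_{x,n}$, $N^-_{x,n}$ and $N_{x,y,i}$ be independent Poisson processes with rates $\beta_0+b(n)$, $a(n)$ and $D$. The system is the minimal solution of
\begin{align}\label{sde}
X_t(x)=X_0(x)&+\sum_{n\ge0}\int_0^t1_{\{X_{s-}(x)=n\}}\,(N^+_{x,n}-N^-_{x,n})(ds)\nonumber\\
&+\sum_{y\sim x}\sum_{i\ge1}\int_0^t\Big[1_{\{X_{s-}(y)\ge i\}}N_{y,x,i}(ds)-1_{\{X_{s-}(x)\ge i\}}N_{x,y,i}(ds)\Big].
\end{align}
The density of a translation invariant distribution is its mean number of particles per site. Our main result is the following.

\begin{theorem}\label{main}
For every $d\ge2$ there is a nonempty open set of parameters $(\beta_0,\beta_2,\delta_1,\delta_3,D)$ in $(0,\infty)^5$ for which the process \eqref{sde} has two translation invariant stationary distributions with finite and different densities. In particular, it is not ergodic.
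\end{theorem}

The proof goes through a spin system on $\{0,1\}^{\Z^d}$. In it, an occupied site becomes vacant at rate $1$, and a vacant site with $k$ occupied neighbours becomes occupied at rate $f(k)$. We consider nondecreasing functions $f=f_\eps$ such that, as $\eps\to0$,
\begin{equation}\label{H}
f(0)=0,\quad f(d-1)=o(\eps),\quad f(d)=1+\eps^{0.51},\quad f(d+1)\sim\eps^{-1},\quad f(2d)\le\eps^{-d}.
\end{equation}

\begin{theorem}\label{spin}
Let $d\ge2$, assume \eqref{H}, and fix a sufficiently small $\eps$. Then every attractive, translation invariant, nearest neighbour spin system whose rates are sufficiently close to those above has at least two stationary distributions.
\end{theorem}

This includes an open set of systems with strictly positive rates that depend on the neighbours only through the number of occupied ones.

The construction and ergodic theory of reaction-diffusion processes are presented in \cite[Part IV]{Chen04}. Ding, Durrett and Liggett \cite{DDL} proved ergodicity in the reversible case, which here means $\beta_0/\delta_1=\beta_2/\delta_3$. Neuhauser \cite{Neu} proved it for small migration rates, and Chen \cite{Chen90} found further ergodic regions by coupling. Phase transitions are known for models in which the empty configuration is absorbing; see \cite{Chen04,DN}. Whether a polynomial model with $\beta_0>0$ can have more than one stationary distribution is posed as an open problem in \cite[Chapter 9]{Chen05}, and we know of no earlier solution. Infinitely many sites are needed for this. Indeed, the model on a finite graph is a weakly reversible reaction network, and all such networks are now known to be positive recurrent \cite{CC,Peng}.

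Coexistence on an open set of parameters is familiar from Toom's rule \cite{Toom,BG85} and from the related model of Durrett and Gray discussed in \cite{HNChen}. Those rules have a preferred direction, which simple random walk does not provide. For a symmetric spin analogue of Schl\"ogl's model, Liu, Guo and Evans \cite{LGE} observed in simulations that the orientation of an interface can decide which phase advances, and they explained coexistence in this way. That mechanism is theirs. We find a regime in which it can be proved, and show that \eqref{sde} reaches this regime.

Here is the idea for $d=2$. Write $f(2)=1+\kappa$. A diagonal interface has many corners, so the occupied phase advances across it at a speed of order $\kappa$. A horizontal interface has few corners. Gaps open in its top row at a rate of order $\eps$, and they destroy the row if $\kappa^2\ll\eps$. For $\kappa=\eps^{0.51}$ both effects are present. A droplet of either phase then lies in a strip that shrinks, and Toom's theorem shows that both phases are stable.

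Section 2 constructs the process. Section 3 shows that the spin system is a scaling limit of \eqref{sde}, by a martingale argument in the spirit of \cite{BL}. Sections 4 and 5 treat the two interfaces. The first uses the pair correlations of the voter model \cite{Liggett}. The second uses G\"artner's transform \cite{Gartner} and the merging of rectangles from bootstrap percolation \cite{AL}. Section 6 combines the estimates by a block construction; compare \cite{BrG}. We do not treat $d=1$, and we do not determine the whole coexistence region.

Throughout, $c$ and $C$ are positive constants that may change from line to line. Points of the driving Poisson processes are called marks.

\section{Stochastic integral equations}

Let $\|\eta\|=\sum_x2^{-|x|_1}|\eta(x)|$ and $\mathbb E=\{\eta\in\N^{\Z^d}:\|\eta\|<\infty\}$. For a finite set $\Lambda$, let $X^\Lambda$ solve \eqref{sde} on $\Lambda$ with the value $0$ outside $\Lambda$. There is a constant $C$ such that
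\[
\beta_0+(b-a)(n)\le C-n,\qquad (b-a)(n')-(b-a)(n)\le C(n'-n)\quad(n'\ge n).
\]
By the first bound, $X^\Lambda$ does not explode. Each mark preserves the coordinatewise order, so $X^\Lambda_t$ increases with $\Lambda$ and with $X_0$. Put $X_t=\lim_{\Lambda\uparrow\Z^d}X^\Lambda_t$. The two bounds show that $e^{-Ct}(1+\|X^\Lambda_t\|)$ is a supermartingale for a suitable $C$. They also give, uniformly in $\Lambda$ and hence in the limit,
\begin{equation}\label{basic}
EX_t(x)\le\max\{C,\sup_yX_0(y)\},\qquad E\|X_t-X'_t\|\le e^{Ct}\|X_0-X'_0\|.
\end{equation}
For the second inequality, apply Gronwall's lemma to the processes started from $X_0\wedge X_0'$ and $X_0\vee X_0'$.

Thus $X$ is locally bounded in $\mathbb E$ and solves \eqref{sde}. The flow property passes to the increasing limit, so $X$ is a Markov process. By \eqref{basic} its semigroup $(P_t)$ preserves bounded continuous functions on $\mathbb E$, and the laws of $X_t$, $t\ge0$, are tight if $X_0$ is bounded. The same Gronwall estimate shows that suppressing the jumps out of $\Lambda$ gives the same limit. So $X$ is the usual reaction-diffusion process of \cite{Chen04,DDL}.

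Given $\Lambda$ and an integer $\bar n$, we define two \emph{truncated processes} $Y^0,Y^1$ on $\{0,\dots,\bar n\}^\Lambda$. They follow \eqref{sde}, except that a particle born or arriving at a site with $\bar n$ particles is discarded. The values outside $\Lambda$ are fixed at $0$ for $Y^0$ and at $\bar n$ for $Y^1$. Checking each kind of mark gives the following comparison.

\begin{lemma}\label{compare}
If $Y^0_0\le X_0$ on $\Lambda$, then $Y^0_t\le X_t$ on $\Lambda$ for all $t$. If $X_0\le Y^1_0$ on $\Lambda$, then $X_t\le Y^1_t$ on $\Lambda$ as long as $X$ has not exceeded $\bar n$ at a site in or adjacent to $\Lambda$.
\end{lemma}

\begin{lemma}\label{overflow}
Given $c_0,c_1>0$, there is an integer $C_*$ such that the following holds for all large $N$. Suppose that $\beta_0\le1$, $\beta_2\le2/N$, $\delta_3\ge c_1/N^2$, $D\le1$ and $X_0=0$. Then, for any distinct points $(x_i,t_i)\in\Z^d\times\N$, $1\le i\le k$,
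\[
P\Big(\sup_{t_i\le t\le t_i+1}X_t(x_i)>C_*N\text{ for all }i\Big)\le e^{-c_0Nk}.
\]
\end{lemma}

\begin{proof}
It suffices to prove the bound for $X^\Lambda$, uniformly in $\Lambda$. We drop the superscript. Fix an integer $c_2\ge3(c_0+1)$ and let $C_*=C_1+c_2$, where $C_1$ is chosen below. Let $W=\bigcup_i\{x_i\}\times[t_i-1,t_i+1]$. Define an increasing process $J_t$, with $J_0=0$, as follows. Whenever $(x,t)\in W$ and $X_{t-}(x)\ge C_1N$, the site $x$ contributes to $J$ at rate $c_2N$, and it also contributes $1$ at each of its upward jumps.

If $X_t(x_i)>C_*N$, then during $[t-1,t]$ the site $x_i$ has either stayed at or above $C_1N$ or made $c_2N$ upward jumps from such levels. On the event of the lemma we therefore have $J_\infty\ge c_2Nk/3$. It remains to prove $Ee^{J_\infty}\le e^{Ck}$.

Put $\omega(x,t)=\max_i\exp\{-|x-x_i|_1-(|t-t_i|-1)^+\}$ and
\[
\Psi_t=e^{J_t}\prod_{x\in\Lambda}\big(1+\omega(x,t)e^{X_t(x)-C_1N}\big),\qquad
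\rho_x=\frac{\omega(x,t)e^{X_t(x)-C_1N}}{1+\omega(x,t)e^{X_t(x)-C_1N}}.
\]
We have $\rho_x\ge1/2$ whenever $x$ contributes to $J$. Hence a birth or an arrival at $x$ multiplies $\Psi$ by at most $1+2e^2\rho_x$. A death at $x$ multiplies it by at most $1-\rho_x/2$. Between jumps, $\log\Psi$ grows at rate at most $(1+2c_2N)\sum_x\rho_x$.

For $y\sim x$ we have $\rho_xX(y)\le\rho_xX(x)+e\rho_yX(y)$, because $X(y)>X(x)$ implies $\rho_x\le e\rho_y$. So the drift of $\Psi$ is at most $\Psi\sum_x\rho_xH(X(x))$, where
\[
H(n)=C\big(N+n+b(n)\big)-a(n)/2
\]
and $C$ does not depend on $C_1$. There is an integer $C_0$ such that $H(n)\le0$ for $n\ge C_0N$, while $H(n)=O(N)$ for $n<C_0N$. Take $C_1=C_0+1$. Then $\rho_x\le\omega(x,t)e^{-N}$ when $X(x)<C_0N$, so for large $N$ the drift is at most $\Psi\sum_x\omega(x,t)$. Both $\log\Psi_0$ and $\int_0^\infty\sum_x\omega(x,t)\,dt$ are at most $Ck$. Thus $Ee^{J_t}\le E\Psi_t\le e^{Ck}$ for all $t$.
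\end{proof}

\section{Convergence to a spin system}

In this section $A,\theta>0$ are fixed and $N\to\infty$. For $\alpha>0$ put
\[
\varphi_\alpha(u)=\int_0^u\log\frac{s}{1+\alpha s^2}\,ds.
\]
The function $\alpha\mapsto\max_{u\ge2}\varphi_\alpha(u)$ is continuous and strictly decreasing. It tends to $\infty$ as $\alpha\to0$ and is negative at $1/4$. Let $\alpha_*<1/4$ be its zero, let $\varphi=\varphi_{\alpha_*}$, and let $u_1<2<u_2$ be the roots of $u=1+\alpha_*u^2$. Then $\varphi$ decreases on $[0,u_1]$, increases on $[u_1,u_2]$ and decreases afterwards, and $\varphi(0)=\varphi(u_2)=0$.

We take
\begin{equation}\label{param}
\beta_0=\frac1{N^2},\quad\beta_2=\frac1N,\quad\delta_1=1-2dD,\quad\delta_3=\frac{\alpha}{N^2},\quad D=\frac{\theta}{u_2N^2}.
\end{equation}
A site with $n$ particles then loses one at the total rate $\bar a(n)=n+\delta_3n(n-1)(n-2)$. Define $\pi(2)=1$ and $\pi(n+1)=\pi(n)b(n)/\bar a(n+1)$ for $n\ge2$. Comparison with a Riemann sum gives
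\begin{equation}\label{pi}
\log\pi(n)=N\varphi_\alpha(n/N)+O(\log N),\qquad 2\le n\le CN,
\end{equation}
locally uniformly in $\alpha$. Also $\pi(n+1)/\pi(n)\le N/(\alpha n)$. By the intermediate value theorem we can choose $\alpha=\alpha_N\to\alpha_*$ so that
\begin{equation}\label{tune}
\sum_{n\ge2N}\pi(n)=2AN^2.
\end{equation}

Let $n_2=\lfloor u_2N\rfloor$ and $c_n=\pi(n+1)\bar a(n+1)$ for $n\ge1$, so that $c_n=\pi(n)b(n)$ for $n\ge2$. Put
\[
R=\sum_{n=1}^{n_2-1}\frac1{c_n}=e^{-N\varphi(u_1)+o(N)},\qquad\Theta=2AN^2R.
\]
Define $h:\N\to[0,1]$ by $h(0)=h(1)=0$, by $\nabla h(n):=h(n+1)-h(n)=1/(Rc_n)$ for $1\le n<n_2$, and by $h(n)=1$ for $n\ge n_2$. By \eqref{pi}, $h(n)$ is exponentially close to $1_{\{n>u_1N\}}$ when $n/N$ stays away from $u_1$. Moreover $\max\nabla h\to0$. Indeed, a maximizer satisfies $n/N\to u_1$, and then $c_{n+j}/c_n\to1$ for each fixed $j$.

For $\gamma\in(0,1/2)$ put $n_-=\max\{n:h(n)\le\gamma\}$ and $n_+=\min\{n:h(n)\ge1-\gamma\}$. A configuration on $\Lambda$ has \emph{type} $\sigma\in\{0,1\}^\Lambda$ if it is at most $n_-$ where $\sigma=0$ and at least $n_+$ where $\sigma=1$. Let
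\begin{equation}\label{Phi}
\Phi(z)=z^2\prod_{n\ge2}\Big(1+\frac z{n(n-1)}\Big)=\frac z\pi\cosh\big(\pi\sqrt{z-1/4}\,\big).
\end{equation}
The second expression comes from the reflection formula for the gamma function.

\begin{prop}\label{limit}
Fix a finite set $\Lambda$, numbers $T,p>0$, an integer $C_*>u_2+1$, and $\gamma<\min\{1/2,p/(4|\Lambda|)\}$. Let $Y$ be $Y^0$ or $Y^1$, with $\bar n=C_*N$. Let $\xi$ be the spin system on $\Lambda$ with death rate $1$ and birth rate $A\Phi(\theta\sum_{y\sim x}\xi(y))$ at $x$. Here $\xi(y)$, for $y\notin\Lambda$, means $0$ in the case of $Y^0$ and $C_*/u_2$ in the case of $Y^1$. Then, for large $N$ and every initial state of type $\sigma$,
\[
\sum_{\sigma'}\big|P(Y_{\Theta T}\text{ has type }\sigma')-P_\sigma(\xi_T=\sigma')\big|<p.
\]
\end{prop}

\begin{proof}
For a function $G$ of the configuration write $\langle G\rangle=E\int_0^{\Theta t}G(Y_s)\,ds$. All estimates below are uniform in $t\le T$ and in the initial state. Let $\cL$ be the generator of $Y$ and let $I_x=\beta_0+D\sum_{y\sim x}Y(y)$, so that $I_x\le C/N$. The definition of $h$ gives
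\[
\cL\,h(Y(x))=U_x-W_x,\qquad U_x=I_x\nabla h(Y(x)),\qquad W_x=\frac{1_{\{Y(x)=n_2\}}}{R\,\pi(n_2)}.
\]

\emph{Step 1: occupation times.} Fix $x$. Put $m(n)=\langle1_{\{Y(x)=n\}}\rangle$ and, for $n\ge2$, $w(n)=m(n)/\pi(n)$. The numbers of jumps $n\to n+1$ and $n+1\to n$ differ by at most one, so
\[
\bar a(n+1)m(n+1)\le(b(n)+C/N)m(n)+1.
\]
This gives $m(1)\le C\Theta/N$, then $w(2)\le CR$, and then $w(n+1)\le(1+C/n^2)w(n)+1/c_n$. Hence
\begin{equation}\label{apriori}
w(n)\le C\Big(R+\sum_{n_2\le j<n}\frac1{c_j}\Big),\qquad 2\le n\le\bar n.
\end{equation}
In particular $m(n)\le CR\pi(n)+e^{o(N)}$, and $m(n)=O(\Theta N^{-n})$ for each fixed $n$. For each small $\eta>0$, the expected time that $Y(x)/N$ spends at distance more than $\eta$ from $\{0,u_2\}$ is therefore at most $\Theta e^{-cN}$. The expected time it spends in $(0,\eta]$ is $O(\Theta/N)$.

We also obtain $\langle W_x\rangle=w(n_2)/R\le C$ and $\langle U_x1_{\{Y(x)=n\}}\rangle\le C/n^2$ for $n\ge1$. So $\langle U_x\rangle\le C$. Finally,
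\begin{equation}\label{emig}
\langle DY(x)\nabla h(Y(x)-1)\rangle=\sum_{n=2}^{n_2}\frac{Dn\,w(n)}{R\,\bar a(n)}=o(1).
\end{equation}

\emph{Step 2: product functions.} Write $h^1=h$ and $h^0=1-h$. Let $F_\sigma=\prod_{y\in\Lambda}h^{\sigma(y)}(Y(y))$, and let $G_{x,\sigma}$ be the same product without the factor at $x$. Only a migration changes two coordinates at once. Therefore
\begin{equation}\label{LF}
\cL F_\sigma=\sum_x(2\sigma(x)-1)\,G_{x,\sigma}(U_x-W_x)+O\Big(\max\nabla h\sum_xU_x\Big).
\end{equation}
Fix $x,\sigma$ and let $G=G_{x,\sigma}$. The same computation gives $\langle|\cL G|\rangle\le C$. Put $m_G(n)=\langle G1_{\{Y(x)=n\}}\rangle$ and $w_G(n)=m_G(n)/\pi(n)$ for $n\ge2$, and set $w_G(1)=0$.

Apply Dynkin's formula to $G1_{\{Y(x)>n\}}$. The cross terms from migrations between $x$ and a neighbour $y$ are bounded by $\langle U_y\rangle$ and by \eqref{emig} at $y$. Thus, uniformly in $n<\bar n$,
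\begin{equation}\label{flux}
\bar a(n+1)m_G(n+1)=b(n)m_G(n)+\langle GI_x1_{\{Y(x)=n\}}\rangle+O(1).
\end{equation}

\emph{Step 3: the birth rate.} Let $z=\theta\sum_{y\sim x}\sigma(y)$, with the stated convention outside $\Lambda$. Apart from an exponentially small fraction of the time, each $Y(y)/N$ with $y\in\Lambda$ is near $0$ or $u_2$. If, for some $y\ne x$, it is near the value that does not correspond to $\sigma(y)$, then $G$ is exponentially small. So $\langle G1_{\{|NI_x-z|>\eta\}}\rangle\le\Theta e^{-cN}$ for each $\eta>0$. For fixed $n$ it follows that
\[
\langle GI_x1_{\{Y(x)=n\}}\rangle=\frac zN\,m_G(n)+o(\Theta N^{-n-1}).
\]
Insert this in \eqref{flux} for $n=0,1,\dots,k$. For fixed $k\ge1$ we get
\[
\frac{w_G(k+1)}R=Az^2\prod_{n=2}^k\Big(1+\frac z{n(n-1)}\Big)\frac{m_G(0)}\Theta+o(1).
\]
Dividing \eqref{flux} by $Rc_n$ shows that $\langle GU_x1_{\{Y(x)=n\}}\rangle=(w_G(n+1)-w_G(n))/R+o(1)$ for fixed $n\ge1$. These terms telescope, and the levels above $k$ contribute at most $C/k$. Letting $k\to\infty$ and using Step 1, we obtain
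\begin{equation}\label{up}
\langle GU_x\rangle=A\Phi(z)\,\Theta^{-1}\langle Gh^0(Y(x))\rangle+o(1).
\end{equation}

\emph{Step 4: the death rate.} Fix a small $\eta>0$ and consider the levels $|n-n_2|\le\eta N$. The sum of $1/c_n$ over these levels is $o(R)$. By \eqref{apriori} and \eqref{flux},
\[
|w_G(n+1)-w_G(n)|\le CR/N^2+C/c_n.
\]
So $w_G(n)=w_G(n_2)+o(R)$ on these levels. Multiply by $\pi(n)$, sum, and use \eqref{pi}, \eqref{tune} and Step 1. This gives
\begin{equation}\label{down}
\langle GW_x\rangle=w_G(n_2)/R=\Theta^{-1}\langle Gh^1(Y(x))\rangle+o(1).
\end{equation}

\emph{Step 5: conclusion.} By \eqref{LF}, \eqref{up} and \eqref{down}, the probability vector $(EF_{\sigma'}(Y_{\Theta t}))_{\sigma'}$ satisfies the integrated forward equation of $\xi$ up to $o(1)$. If $Y_0$ has type $\sigma$, this vector starts within $2\gamma|\Lambda|<p/2$ of $\delta_\sigma$ in the $\ell^1$ norm. By Gronwall's lemma and the contraction property of the semigroup of $\xi$, at time $T$ it is within $p/2+o(1)$ of the law of $\xi_T$.

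It remains to show that $e(T)\to0$, where $e(t)=E[(h^0h^1)(Y_{\Theta t}(x))]$. Since $\gamma$ is fixed, this will give $EF_{\sigma'}(Y_{\Theta T})=P(Y_{\Theta T}\text{ has type }\sigma')+o(1)$. By concavity, $\cL(h^0h^1)(Y(x))\le U_x+W_x$. Sum \eqref{up} and \eqref{down} over the values of $\sigma$ off $x$, at the times $s$ and $T$. This yields $e(T)\le e(s)+C(T-s)+o(1)$. Step 1 gives $\int_0^Te(s)\,ds=o(1)$. Averaging over $s$ close to $T$ finishes the proof.
\end{proof}

We now choose $A$ in terms of $\theta$. Put
\begin{equation}\label{choice}
\eps=\frac{\Phi(\theta d)}{\Phi(\theta(d+1))},\qquad A=\frac{1+\eps^{0.51}}{\Phi(\theta d)},\qquad f(k)=A\Phi(\theta k).
\end{equation}

\begin{lemma}\label{rates}
As $\theta\to\infty$, we have $\eps\to0$ and the rates \eqref{choice} satisfy \eqref{H}.
\end{lemma}

\begin{proof}
By \eqref{Phi}, $\log\Phi(z)\sim\pi\sqrt z$ as $z\to\infty$. So $\eps\to0$ and, for $k\ge1$,
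\[
\frac{\log f(k)}{\log(1/\eps)}\longrightarrow\frac{\sqrt k-\sqrt d}{\sqrt{d+1}-\sqrt d}.
\]
By strict concavity of the square root, the limit is less than $-1$ for $k=d-1$ and less than $d$ for $k=2d$. The other conditions hold by definition.
\end{proof}

\section{Growth of the vacant phase}

In this section and the next, $\xi$ is the spin system with rates \eqref{H} and $\eps\to0$. We write
\[
\kappa=\eps^{0.51},\qquad\lambda=\lceil\log^2(1/\eps)\rceil,\qquad L=\lceil\eps^{-d-3}\rceil.
\]
Each site receives death marks at rate $1$ and, for $1\le k\le2d$, $k$-marks at rate $f(k)-f(k-1)$. A $k$-mark makes the site occupied if at least $k$ of its neighbours are occupied.

Let $S:\Z^d\to\Z$ be linear with $S(e_2)=1$, and write $z^\perp=(z_1,z_3,\dots,z_d)$. Then $z\mapsto(S(z),z^\perp)$ is a bijection onto $\Z\times\Z^{d-1}$. Given integers $H,J\ge1$, define
\begin{align*}
B(j,m)&=\{z:|S(z)-jH|\le JH,\ z^\perp\in Lm+[0,L)^{d-1}\},\\
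\Lambda(j,m)&=\{z:|S(z)-jH|\le(J+5)H,\ z^\perp\in Lm+[-L,2L)^{d-1}\}
\end{align*}
for $(j,m)\in\Z\times\Z^{d-1}$. The \emph{blocks} $B(j,m)$ are overlapping translates of one another. Put $\Lambda=\Lambda(0,0)$. Its size will always be bounded by a power of $1/\eps$.

We shall study $\xi$ on $B(\pm1,0)$ up to a time $T\le\eps^{-2}$. A change of boundary condition on the faces of $\Lambda$ defined by $z^\perp$ can be felt there only if some self-avoiding path of $L-2$ sites carries marks at increasing times. The probability of this is at most $|\Lambda|(C\eps^{-d-2})^{L-2}/(L-2)!=o(1)$. In the proofs we may therefore identify opposite faces. That is, we work on the cylinder $\Z^d/\Gamma$, where
\[
\Gamma=\{z:S(z)=0,\ z^\perp\in3L\Z^{d-1}\}.
\]

\begin{prop}\label{vacant}
Let $S(z)=z_2+\dots+z_d$, $H=\lambda$, $J=1$ and $T=\eps^{-2}$. Keep all sites in or adjacent to $\Lambda^c$ occupied. Suppose that the other sites of the blocks $B(0,m)$, $|m|_\infty\le1$, are vacant at time $0$. Then, with probability $1-o(1)$, the blocks $B(1,0)$ and $B(-1,0)$ are vacant at time $T$.
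\end{prop}

\begin{proof}
\emph{Step 1: an upper bound.} Call $S(z)+6H$ the \emph{level} of $z$. Each level of the cylinder has $n_0=(3L)^{d-1}$ sites. A site is \emph{below} $z$ if it belongs to $z-\N e_2-\dots-\N e_d$. An occupied site $z$ is \emph{maximal} if $z+e_2,\dots,z+e_d$ are vacant.

Define a process $\Xi$ from the same marks as $\xi$. It starts from the set $\{S<-H\}$. A death mark acts only at a maximal site of positive level. When a birth occurs at $z$, all sites below $z$ are occupied as well. Thus every site below an occupied site is occupied. Stop $\Xi$ at the first time $\sigma$ at which it reaches $S=-1$.

Define a mirror image of $\Xi$ on the side $S>0$. Since $f(0)=0$, the union of the two processes contains $\xi$ until one of them is stopped. So it suffices to show that, with probability $1-o(1)$, we have $\sigma>T$ and $\Xi_T$ has no site of level at least $4H$.

\emph{Step 2: a functional of one row.} A \emph{row} is a line in the direction $e_1$, which is a cycle of length $3L$. Let $r=\lceil\eps^{-0.505}\rceil$. For $\zeta\in\{0,1\}^{\Z/3L\Z}$ put $|\zeta|=\sum_x\zeta(x)$ and
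\[
D_k=\#\{x:\zeta(x)\ne\zeta(x+k)\},\qquad U(\zeta)=|\zeta|+\sum_{k=1}^r\frac{(r-k)^2}{r^3}D_k.
\]
The coefficients sum to at most $1/3$. So changing a $0$ into a $1$ increases $U$ by an amount in $[1/3,5/3]$. If two $1$'s are changed into $0$'s at once, the increment of $U$ is at most the sum of the two separate increments.

Let $\cL_0$ be the voter generator. For each adjacent pair with different values it makes an \emph{up move}, changing the $0$, and a \emph{down move}, changing the $1$, each at rate one. Then $\cL_0|\zeta|=0$ and $\cL_0D_k=2(D_{k+1}+D_{k-1}-2D_k)$, with $D_0=0$. Summation by parts and $D_k\le2|\zeta|$ give
\begin{equation}\label{voter}
\cL_0U\le-2D_1/r+8|\zeta|/r^2.
\end{equation}

In each row of $\Xi$ set $\zeta(x)=\Xi(x)\vee\Xi(x+1)$. The adjacent pairs on which $\zeta$ differs correspond to the patterns $100$ and $001$ of $\Xi$, which we call \emph{ends}. A \emph{hole} is a pattern $101$ whose two occupied sites are maximal. A \emph{triple} is a pattern $111$ whose three sites are maximal.

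Give weight $(5d)^n$ to each site, row or pattern of level $n\ge1$. Let $M$, $M_e$, $M_h$ and $M_3$ be the total weights of the occupied sites, ends, holes and triples. Let $\mathcal U$ be the weighted sum of $U(\zeta)$ over the rows. The sites below $z$ have total weight at most twice that of $z$.

\emph{Step 3: the drift of $\mathcal U$.} If $z$ is vacant, so are $z+e_2,\dots,z+e_d$. There are three kinds of births at $z$.
\begin{enumerate}
\item[(a)] Both $z\pm e_1$ are occupied. The rate is at most $f(d+1)$. Every added site has both row neighbours occupied, so no $\zeta$ changes.
\item[(b)] Exactly one of $z\pm e_1$ is occupied, and so are all of $z-e_2,\dots,z-e_d$. The rate is $1+\kappa$, and only $z$ is added. This is the up move of an end.
\item[(c)] In all other cases the rate is at most $f(d-1)$, and it is zero unless $z$ has an occupied neighbour. These births contribute $o(\eps)(M+n_0)$ to the drifts of $\mathcal U$ and $M_h$.
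\end{enumerate}
A death changes one value of $\zeta$ for each vacant row neighbour of the dying site. Each such change is either the down move of an end or occurs at a pattern $101$. Changes of the second kind contribute at most $-\frac23M_h$ to the drift of $\mathcal U$.

Some voter moves are missing from this list. Suppose that the down move of an end of weight $w$ is missing, because its occupied site $z$ has $z+e_i$ occupied for some $i\ge2$. Then the translate of this end by $e_i$ is also an end, and its up move is missing from (b). The first omission raises the drift by at most $5w/3$. The second lowers it by at least $5dw/3$, and it is used for at most $d-1$ ends. So the omissions do not increase the drift. Writing $\cL$ for the generator of $\Xi$, we get from \eqref{voter} that
\begin{equation}\label{driftU}
\cL\mathcal U\le-(2/r-2\kappa)M_e-\tfrac23M_h+16M/r^2+o(\eps)(M+n_0).
\end{equation}

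\emph{Step 4: the drift of $M_h$.} A death at the centre of a triple creates a hole. Apart from births of kind (c), a hole can be destroyed only by a birth at its centre, a death at one of its two sides, or a birth of kind (b) directly above a side. To see this, recall that a birth of kind (a) adds only sites with two occupied row neighbours, and no site directly above a hole has this property. Hence
\begin{equation}\label{driftO}
\cL M_h\ge M_3-2\eps^{-1}M_h-o(\eps)(M+n_0).
\end{equation}

\emph{Step 5: a Lyapunov function.} We claim that $M\le C(M_e+M_h+M_3)$. Call a vacant site with an occupied row neighbour a \emph{rim site}. If a rim site $z$ is not the centre of an end or a hole, then $z+e_i$ is a rim site for some $i\ge2$. So every rim site is below such a centre, and the rim sites have total weight at most $2(M_e+M_h)$. If a maximal site $z$ is not the centre of a triple, then one of $z\pm e_1,z+e_2,\dots,z+e_d$ is a rim site. Every occupied site is below a maximal one. The claim follows.

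Put $V=\mathcal U-\eps M_h/6$, so that $M/2\le V\le4M$. We have $\kappa=o(1/r)$, $\eps=o(1/r)$ and $r^{-2}=o(\eps)$. Therefore \eqref{driftU}, \eqref{driftO} and the claim give
\[
\cL V\le-\tfrac\eps6(M_e+M_h+M_3)+o(\eps)(M+n_0)\le-c\eps V+n_0.
\]
Since $V_0\le8n_0(5d)^{5H}$, optional stopping gives
\[
P(\sigma\le T)\le2(V_0+n_0T)(5d)^{1-6H}=o(1).
\]
Also $E[V_T;\sigma>T]\le e^{-c\eps T}V_0+n_0/(c\eps)$, which is bounded by a power of $1/\eps$. An occupied site of level at least $4H$ would force $V_T\ge(5d)^{4H}/2$. Markov's inequality finishes the proof.
\end{proof}

\section{Growth of the occupied phase}

Put $\ell=\lceil\eps^{-0.2}\rceil$, $q=1+\kappa$ and $\mu=(\sqrt q-1)^2$. In this section
\[
S(z)=z_1+z_2+10\ell(z_3+\dots+z_d),\qquad H=\ell,\qquad T=\frac{\ell\log q}\mu\sim4\eps^{-0.71}.
\]
A \emph{cell} is a translate of $[0,\ell)^2\times[0,\lambda)^{d-2}$. A configuration is \emph{dense} on a block if every cell contains at most $K_0$ vacant sites of that block.

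\begin{prop}\label{occupied}
There are integers $K_0,J$, depending only on $d$, with the following property. Keep all sites outside $\Lambda$ vacant, and suppose that $\xi_0$ is dense on each $B(0,m)$ with $|m|_\infty\le1$. Then $\xi_T$ is dense on $B(1,0)$ and $B(-1,0)$ with probability $1-o(1)$, uniformly in $\xi_0$.
\end{prop}

We work on the cylinder. The $k$-marks with $k\le d$ are called \emph{birth marks}; their total rate is $q$. Birth marks and death marks are \emph{slow}. The $(d+1)$-marks are \emph{fast}; their rate is at least $1/(2\eps)$. Put $\tau=\eps\lambda$.

A slow mark $(z,t)$ is a \emph{flaw} if some neighbour of $z$ has a death mark in $[t-\tau,t)$. We also call $(z,0)$ a flaw if $|S(z)|\le J\ell$ and $\xi_0(z)=0$. A slow mark $(z,t)$ is \emph{irregular} if there is a flaw $(z',t')$ with $|z-z'|_\infty\le\lambda$ and $t-\lambda^2\le t'\le t$. Otherwise it is \emph{regular}. These notions do not depend on the future.

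A \emph{sweep} of a rectangular set $W$ is a unit time interval with two properties. First, it contains no death mark in or adjacent to $W$. Second, its last half contains birth marks at all sites of $W$ in increasing lexicographic order, followed by birth marks at all sites of $W$ in decreasing order.

For the integer $K$ of the next lemma we set
\[
K_0=K+3^dK(4K)^d,\qquad K_1=K+2^dK_0,\qquad J=11+40dK_1.
\]

\begin{lemma}\label{sparse}
There are constants $K,K'$, depending only on $d$, such that with probability $1-o(1)$ the following hold within distance $2\lambda$ of $\Lambda$ and up to time $2T$.
\begin{enumerate}
\item[\rm(1)] In any time interval of length $\eps^{-0.59}$, each cell has at most $K$ flaws at positive times. Each cell has at most $K$ death marks in $[T-\tau,T]$.
\item[\rm(2)] Each site has a fast mark in every interval of length $\tau$, and at most $\lambda$ slow marks in every interval of length one.
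\item[\rm(3)] Each rectangular set with sides at most $4K_1$ has a sweep in every interval of length $\lambda$.
\item[\rm(4)] No two slow marks occur within time $\eps^{K'}$ of each other.
\end{enumerate}
\end{lemma}

\begin{proof}
For any fixed $J$ and small $\eps$, the region has space-time volume at most $\eps^{-C}$, where $C$ depends only on $d$. By enlarging or shrinking intervals, we need only consider polynomially many of them. Part (4) follows by counting pairs of marks. In (2) and (3), each failure has probability at most $e^{-c\lambda}$, which is smaller than any power of $\eps$.

For (1), let $v=\ell^2\lambda^{d-2}\eps^{-0.59}$. Given $K$ flaws in a cell and an interval, join each one to a death mark that makes it a flaw. This gives a forest of slow marks with $K$ edges and at most $K$ components. In the expected number of such forests, each root contributes a factor $Cv$ and each edge a factor $C\tau$. The expectation is therefore at most $C_K(v\tau)^K$, and $v\tau=O(\lambda^{d-1}\eps^{0.01})$. The same bound applies to $K$ deaths in a cell during $[T-\tau,T]$. Now take $K$ large.
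\end{proof}

We next define a growing slab $\cA_t$. A \emph{layer} is obtained by fixing $z_3,\dots,z_d$. Each layer is divided into \emph{columns}, indexed by $x=z_1-z_2$ in a cycle of length $6L$. Along a column, $S$ changes in steps of two.

Start from $\cA_0=\{|S|\le J\ell\}$. The set $\cA_t$ will meet each column in an interval. In a given layer, let $J\ell+g_t(x)$ be the value of $S$ at the \emph{top site} of this interval. We shall always have $|g(x+1)-g(x)|=1$. Call $x$ a \emph{valley} if $g(x\pm1)=g(x)+1$ and a \emph{peak} if $g(x\pm1)=g(x)-1$. The heights change only by the following rules.
\begin{enumerate}
\item[(i)] A regular birth mark at the site just above the top site of a valley $x$ increases $g(x)$ by two.
\item[(ii)] A regular death mark at the top site of a peak $x$ decreases $g(x)$ by two.
\item[(iii)] An irregular death mark at the top site of any column $x$ replaces $g$ by the function $y\mapsto\min\{g(y),g(x)-2+|y-x|\}$.
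\end{enumerate}
The bottom of the slab follows the mirror image of these rules. Stop at the first time $\sigma$ at which some height, on either side, leaves $(-\ell,3\ell)$. Until then, rule (iii) lowers each height by at most two, and only within distance $4\ell$ of $x$.

\begin{lemma}\label{advance}
With probability $1-o(1)$, we have $\sigma>T$ and $\cA_T\supset\{|S|\le(J+1)\ell\}$.
\end{lemma}

\begin{proof}
Consider the top of one layer and put $Z_t(x)=q^{-g_t(x)/2}$. Since $\kappa\ell\to0$, we have $Z=1+o(1)$ up to time $\sigma$. If all marks were regular, the drift of $Z(x)$ would be $(1-q)Z(x)$ at a valley, $(q-1)Z(x)$ at a peak, and zero elsewhere. In all three cases this equals
\[
\sqrt q\,\big(Z(x-1)+Z(x+1)\big)-(1+q)Z(x)=\sqrt q\,\Delta Z(x)-\mu Z(x).
\]
This is G\"artner's identity. Consequently
\[
dZ_t(x)=(\sqrt q\,\Delta-\mu)Z_t(x)\,dt+dM_t(x)+dQ_t(x).
\]
Here $M(x)$ is the compensated sum of the jumps that the marks in column $x$ would cause if they were regular. These martingales have no common jumps. Their jumps are $O(\kappa)$, and their predictable quadratic variations grow at rate $O(\kappa^2)$. The process $Q$ collects the corrections at irregular marks.

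Each correction to $Z(y)$ is $O(\kappa)$ and comes from a mark in the same layer, within distance $C\ell$ of the initial top site of column $y$. Assume the conclusions of Lemma \ref{sparse}. By (1) and the density of $\xi_0$, at most $CT\eps^{0.59}\le C\eps^{-0.12}$ flaws can make such marks irregular. By (2), each flaw is responsible for at most $C\lambda^{d+3}$ marks. So the total variation of $Q(y)$ on $[0,T\wedge\sigma]$ is at most $\kappa\eps^{-0.13}$.

Let $p_s$ be the kernel of $e^{s\sqrt q\Delta}$ on the cycle. For $s\le T$ we have $p_s(y)\le C/(1+\sqrt s+|y|)$. Since $Z_0=1+O(\kappa)$, Duhamel's formula gives, for $t<\sigma$ with $t\le T$,
\[
Z_t(x)=e^{-\mu t}+O(\kappa)+\sum_y\int_0^te^{-\mu(t-s)}p_{t-s}(x-y)\,\big(dM_s(y)+dQ_s(y)\big).
\]
The contribution of $Q$ is at most $\kappa\eps^{-0.13}\sum_yC/(1+|y|)\le\kappa\eps^{-0.14}$ in absolute value.

For fixed $t$ and $x$, the contribution of $M$, stopped at $\sigma$, is the final value of a martingale. Its jumps are $O(\kappa)$ and its predictable quadratic variation is $O(\kappa^2\sqrt T)=O(\kappa^2\eps^{-0.355})$. By Bernstein's inequality for martingales, its absolute value exceeds $\kappa\eps^{-0.19}$ with probability at most $2\exp(-c\eps^{-0.025})$.

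Take a union bound over both sides, all layers, all columns, and a time grid of mesh $\eps^{K'}$ to which $T$ is added. Since $e^{-\mu t}=q^{-\ell t/T}$, with probability $1-o(1)$ we have
\[
g_t(x)=2\ell t/T+O(\eps^{-0.19})=2\ell t/T+o(\ell)
\]
at all grid times $t<\sigma$. By (4), no height changes by more than two between grid times. Hence $\sigma>T$ and $g_T>\ell$.
\end{proof}

From now on we assume the conclusions of Lemmas \ref{sparse} and \ref{advance}. For $t\le T$ we have
\[
\{|S|\le(J-1)\ell\}\subset\cA_t\subset\{|S|\le(J+3)\ell\}.
\]
Together with $|g(x+1)-g(x)|=1$, this gives
\begin{equation}\label{support}
z\in\cA_t,\quad S(z)\ge-(J-11)\ell\quad\Longrightarrow\quad z-e_1,\dots,z-e_d\in\cA_t.
\end{equation}
The mirror image of \eqref{support} holds as well.

We enclose the flaws in $\Lambda\times[0,T]$ in small space-time \emph{boxes}. Start with the box $(z+[-1,1]^d)\times[t,t+\lambda]$ for each flaw $(z,t)$. If two boxes have intersecting time intervals and spatial distance at most two in the supremum norm, replace them by the smallest box containing both. Repeat until no such pair remains.

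A box made from $k$ flaws has sides at most $4k$ and duration at most $k\lambda$. Counting the initial flaws, a cell has at most $K_1$ flaws in a time interval of length $\eps^{-0.59}$. The first box made from more than $K_1$ flaws would be made from at most $2K_1$, and so would fit into one cell and one such interval. Hence every box is made from at most $K_1$ flaws.

By Lemma \ref{sparse}(3), each final box contains a sweep of its spatial part after its last flaw. Shorten the box so that it ends at the end of this sweep. The resulting closed boxes have the following properties.
\begin{enumerate}
\item[(B1)] If $(z,t)$ is a flaw in $\Lambda\times[0,T]$, then $z$ and its neighbours are in a box at time $t$.
\item[(B2)] Boxes that are present at the same time are at distance at least three. In particular, a site that is in no box has at most one neighbour in a box.
\item[(B3)] Every slow mark in or adjacent to a box, during its lifetime, is irregular.
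\end{enumerate}

\begin{lemma}\label{inside}
Let $t\le T$ and $z\in\cA_t$. If $(z,t)$ is in no box and $z$ has no death mark in $[t-\tau,t]$, then $\xi_t(z)=1$.
\end{lemma}

\begin{proof}
Let $s\le t$ be the last time at which a box containing $z$ ends, or $z$ is added to $\cA$, or $z$ has a death mark. If there is no such time, then $z\in\cA_0$ and $(z,0)$ is not a flaw, so $z$ is occupied throughout $[0,t]$.

Otherwise it suffices to show that $z$ is occupied at some time in $[s,t]$. There are finitely many possible values of $s$ over all sites. By induction on these values, we may use the lemma at all times before $s$. By symmetry we assume $S(z)\ge0$.

\emph{Case 1: a box with spatial part $W\ni z$ ends at $s$.} By the choice of $J$, \eqref{support} applies throughout $W$. By (B3), no site of $W$ is added to $\cA$ during the final sweep. So each $z'\in W\cap\cA_s$, together with all $z'-e_i$, belongs to $\cA$ throughout the sweep.

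Those $z'-e_i$ that lie outside $W$ are in no box, by (B2). By the induction hypothesis they are occupied during the last half of the sweep. Those inside $W$ precede $z'$ in lexicographic order. The increasing sequence of birth marks therefore occupies all of $W\cap\cA_s$.

In the remaining cases we may assume that $z$ is in no box during $[s,t]$.

\emph{Case 2: $z$ is added at $s$.} The birth mark is regular, so it is not a flaw. No neighbour of $z$ has a death mark in $[s-\tau,s)$, and by (B3) none is in a box. By \eqref{support} and the induction hypothesis, $z-e_1,\dots,z-e_d$ are occupied just before $s$. So $\xi_s(z)=1$.

\emph{Case 3: $z$ has a death mark at $s$.} Then $s+\tau<t$, and $z$ remains in $\cA$. By (B1) there is no flaw at $z$ or at a neighbour of $z$ in $\Lambda$ during $[s,t]$. Hence none of these neighbours has a death mark in $[s-\tau,s+\tau]$.

If $z$ is not a top site, it has at least $d+2$ neighbours in $\cA_{s-}$. By (B2), at most one of them is in a box. If $z$ is a top site, then the mark is regular and the column is not a peak, since $z$ was not removed. So $z$ has at least $d+1$ neighbours in $\cA_{s-}$, and by (B3) none is in a box.

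Either way, $d+1$ neighbours are occupied just before $s$, and they stay occupied until $s+\tau$. A fast mark in $(s,s+\tau]$ then occupies $z$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{occupied}]
By Lemmas \ref{advance} and \ref{inside}, a site of $B(\pm1,0)$ that is vacant at time $T$ is in a box or has a death mark in $[T-\tau,T]$. A cell has at most $K$ sites of the second kind.

A box present at time $T$ contains no initial flaw, since its duration is at most $K_1\lambda<T$. By Lemma \ref{sparse}(1), it is made from at most $K$ flaws and so has at most $(4K)^d$ sites. For the same reason, at most $3^dK$ such boxes meet a given cell. Each cell therefore contains at most $K_0$ vacant sites of the block.
\end{proof}

\section{Non-ergodicity}

Suppose that each $(k,j,m)\in\N\times\Z\times\Z^{d-1}$ is labelled good or bad at random, and that all points with $k=0$ are good. Call $(k,j,m)$ an \emph{error} if it is bad although, for $j'=j-1$ or for $j'=j+1$, all the points $(k-1,j',m')$ with $|m'-m|_\infty\le1$ are good.

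\begin{theorem}[Toom \cite{Toom}]\label{toom}
There is $p_0>0$, depending only on $d$, with the following property. If $P(\text{all points of }F\text{ are errors})\le p_0^{|F|}$ for every finite set $F$, then each point is good with probability at least $0.9$.
\end{theorem}

This is Toom's stability theorem for the monotone rule given by the two sets $\{\pm1\}\times\{-1,0,1\}^{d-1}$. It applies because their convex hulls are disjoint. The errors need not be independent. By monotonicity, labels that are better than the rule prescribes do no harm.

\begin{proof}[Proof of Theorem \ref{main}]
\emph{Step 1: the parameters.} Let $p>0$ be a small number, depending only on $d$, to be fixed in Step 2. By Lemma \ref{rates}, we can fix $\theta$ so large that the failure probabilities in Propositions \ref{vacant} and \ref{occupied}, for the rates \eqref{choice}, are less than $p$. We may also assume that a dense configuration occupies at least half of its block. Indeed, a block of Section 5 is a disjoint union of segments of $2J\ell+1$ sites in the direction $e_2$, and each segment is covered by $2J+1$ cells.

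Take $C_*>u_2+1$ from Lemma \ref{overflow}, with $c_0=1-\varphi(u_1)$ and $c_1=\alpha_*/2$. Then $\Theta e^{-c_0N}\to0$. Choose $\gamma$ small and then $N$ large, so that Proposition \ref{limit} applies to both pairs $(\Lambda,T)$, from Sections 4 and 5. Use the parameters \eqref{param}.

\emph{Step 2: two block constructions.} In each construction put $t_0=\Theta T$, and label $(k,j,m)$ according to the restriction of $X_{kt_0}$ to $B(j,m)$.

For the \emph{low phase}, start from $X_0=0$ and use the blocks of Proposition \ref{vacant}. A block is good if $X\le n_-$ on it. If the blocks $B(j',m')$, $|m'-m|_\infty\le1$, are good at time $(k-1)t_0$, run $Y^1$ in $\Lambda(j',m)$ from that time. Start it from $n_-$ on those blocks and from $\bar n$ elsewhere. Its limiting spin system is dominated by the one in Proposition \ref{vacant}.

For the \emph{high phase}, start from $X_0\equiv n_+$ and use the blocks of Proposition \ref{occupied}. A block is good if $1_{\{X\ge n_+\}}$ is dense on it. In the same situation as above, run $Y^0$ in $\Lambda(j',m)$ from the state $n_+1_{\{X\ge n_+\}}$.

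Say that $(k,j,m)$ is a \emph{local failure} if, for $j'=j-1$ or $j'=j+1$, such a truncated process is run and is not good on $B(j,m)$ at time $kt_0$. By Propositions \ref{limit}, \ref{vacant} and \ref{occupied}, this has conditional probability less than $4p$, given the past up to time $(k-1)t_0$.

Let $\Lambda^+(j,m)$ consist of the sites in or adjacent to $\Lambda(j\pm1,m)$. For fixed $k$, local failures with disjoint sets $\Lambda^+$ are conditionally independent. Say that $(k,j,m)$ is an \emph{overflow} if $X$ exceeds $\bar n$ in $\Lambda^+(j,m)$ during $[(k-1)t_0,kt_0]$. By Lemma \ref{compare}, every error in the high phase is a local failure. Every error in the low phase is a local failure or an overflow.

Each set $\Lambda^+$ meets a number of others that is bounded in terms of $d$. So every finite $F$ has a subset $F'$, with $|F'|\ge|F|/C_d$, in which any two points have disjoint sets $\Lambda^+$ or have times $k$ differing by at least two. By successive conditioning, any $i$ given points of $F'$ are all local failures with probability at most $(4p)^i$. In the low phase, Lemma \ref{overflow} shows that they are all overflows with probability at most
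\[
\big(|\Lambda^+|(t_0+2)e^{-c_0N}\big)^i\le(4p)^i,
\]
provided $N$ was chosen large enough. If all points of $F'$ are errors, then at least half of them are of one kind. For nonempty $F$ this gives
\[
P(\text{all points of }F\text{ are errors})\le2^{|F'|+1}(4p)^{|F'|/2}\le(64p)^{|F|/(2C_d)}.
\]
Fix $p$ so that the right side is at most $p_0^{|F|}$. Theorem \ref{toom} and translation invariance now give, for every $k$,
\begin{equation}\label{gap}
P(X_{kt_0}(0)\ge n_+)\le0.1\ \text{ in the low phase},\qquad
P(X_{kt_0}(0)\ge n_+)\ge0.45\ \text{ in the high phase}.
\end{equation}

\emph{Step 3: an open set.} Keep $N$, $\bar n$, $n_\pm$, the blocks and the two times $t_0$ fixed. The bounds on local failures are finitely many strict inequalities for Markov chains with finitely many states. So they persist under small changes of all five parameters. The hypotheses of Lemma \ref{overflow} persist as well. Thus \eqref{gap} holds on an open neighbourhood of \eqref{param}.

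\emph{Step 4: stationary distributions.} The laws of the process started from $0$ are tight and increase with time. They converge to a translation invariant stationary distribution $\nu_-$, and $\nu_-(\eta(0)\ge n_+)\le0.1$.

In the high phase, let $\nu$ be a limit point of the Ces\`aro averages of the laws of $X_{kt_0}$. Then $\nu$ is translation invariant, $\nu P_{t_0}=\nu$, and $\nu(\eta(0)\ge n_+)\ge0.45$. Hence
\[
\nu_+=\frac1{t_0}\int_0^{t_0}\nu P_t\,dt
\]
is stationary. By monotonicity, each $\nu P_t$ dominates $\nu_-$. A site with at least $n_+$ particles falls below $n_+$ at rate at most $a(n_+)+2dDn_+$. So $\nu P_t(\eta(0)\ge n_+)>0.4$ for small $t$.

The one-site marginals of $\nu_-$ and $\nu_+$ are thus ordered and different. Their means are finite by \eqref{basic}, and so they are different too.
\end{proof}

\begin{proof}[Proof of Theorem \ref{spin}]
Take $p$ as above, and $\eps$ so small that the failure probabilities in Propositions \ref{vacant} and \ref{occupied} are less than $p$. These are finitely many strict inequalities for finite Markov chains, so they hold for all nearby rates. An attractive spin system has an order preserving graphical construction. In it, the system lies between the finite systems with vacant and with occupied boundary.

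Step 2 of the preceding proof therefore applies, with these finite systems in place of $Y^0,Y^1$ and with no overflows. It shows that the lower stationary distribution has density at most $0.1$, while the upper one has density at least $0.45$.
\end{proof}

\end{document}
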